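\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{assumption}{Assumption}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tl}{\mathfrak{t}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title[Unoriented anisotropic boundary regularity]{Boundary regularity for unoriented anisotropic minimal hypersurfaces}
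\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study unoriented hypersurfaces in $\R^{m+1}$ with $C^{1,\alpha}$ boundary, for an arbitrary smooth, even, uniformly elliptic integrand. We prove an Allard-type boundary regularity theorem for integral varifolds with bounded anisotropic mean curvature. We then show that anisotropic minimizers modulo two are regular at almost every boundary point, and in fact outside a closed set of dimension strictly less than $m-1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Allard \cite{All75} proved that a stationary integral varifold is regular near any boundary point at which it blows up to a half-plane with multiplicity one, and Bourni \cite{Bou} extended his theorem to boundaries of class $C^{1,\alpha}$. The monotonicity formula and dimension reduction show that, for a hypersurface minimizing area modulo two, such a blowup exists at almost every boundary point. Thus for the area functional,
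\[
\text{solutions of the unoriented Plateau problem are regular at almost every boundary point.}
\]

For anisotropic energies, both steps of this argument break down, since both use the monotonicity formula. Unoriented anisotropic minimizers and their interior regularity go back to Almgren \cite{Alm}, but to our knowledge it was not known whether their regular boundary points are even dense. Nor are we aware of a boundary version of the regularity theorem for anisotropic varifolds. In this paper we settle both questions in codimension one.

In the interior, minimizing hypersurfaces are regular outside an $\cH^{m-2}$-null set \cite{SSA}, and Allard \cite{All86} proved an $\varepsilon$-regularity theorem for varifolds lying in a thin slab; see \cite{DFT} for recent developments. At the boundary, Hardt \cite{Har} obtained regularity of minimizers, also modulo two, at points where the support has a supporting hyperplane. The known $\varepsilon$-regularity theorems concern almost minimizing currents \cite{DS} or surfaces that are assumed to be Lipschitz graphs \cite{DR}. Recently, Novack and Resende \cite{NR} found a flat blowup at every boundary point of an anisotropic minimizing \emph{integral} hypercurrent. In place of the monotonicity formula they use the polar angle around the boundary, which Hardt and Simon \cite{HS} showed to be single-valued on an oriented hypersurface. On an unoriented one it is not: the core of a M\"obius band links the boundary of the band.

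Our main result is the following; the terminology is fixed in Section \ref{sec:notation}. Throughout, $m\ge2$, $\alpha\in(0,1)$, and $F$ is a smooth, even, uniformly elliptic integrand.

\begin{theorem}[Partial boundary regularity modulo two]\label{thm:main}
There is $\sigma=\sigma(m,F,\alpha)>0$ with the following property. If $\Gamma$ is an $(m-1)$-dimensional $C^{1,\alpha}$ submanifold of an open set $U\subset\R^{m+1}$ and $T$ is an $\bF$-minimizer modulo two in $U$ with boundary $\Gamma$, then:
\begin{enumerate}
\item[(i)] the singular boundary points form a relatively closed set whose compact subsets have upper Minkowski dimension at most $m-1-\sigma$;
\item[(ii)] a point $p\in\Gamma$ is regular if and only if ${\rm Reg}_iT$ is orientable in some neighborhood of $p$.
\end{enumerate}
\end{theorem}

The proof rests on two results for varifolds which require no minimality. Write $x=(z,x_m,x_{m+1})$ with $z\in\R^{m-1}$, and set $H=\{x_m\ge0,\ x_{m+1}=0\}$.

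\begin{theorem}[Boundary $\varepsilon$-regularity]\label{thm:eps}
There are $\varepsilon>0$ and $\beta\in(0,\alpha]$, depending only on $m$, $F$, and $\alpha$, with the following property. Let $\Gamma$ be the graph of $g:\R^{m-1}\to\R^2$, where $g(0)=0$ and $\|Dg\|_{C^{0,\alpha}}\le\varepsilon$. Let $V$ be an integral $m$-varifold in $\bB_1$ such that
\begin{enumerate}
\item[(a)] $V$ has $F$-mean curvature at most $\varepsilon$ in $\bB_1\setminus\Gamma$;
\item[(b)] $\dist(x,H)\le\varepsilon$ for all $x\in\spt\|V\|$;
\item[(c)] $\big|\int\phi\,d\|V\|-\int_H\phi\,d\cH^m\big|\le\varepsilon$ for all $\phi\in C^1_c(\bB_1)$ with $|\nabla\phi|\le1$.
\end{enumerate}
Then in $\bB_{1/16}$, $V$ is a multiplicity one $C^{1,\beta}$ hypersurface with boundary $\Gamma$.
\end{theorem}

The second result applies to varifolds that satisfy, for balls compactly contained in their domain, the mass ratio bounds
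\begin{equation}\label{eq:AR}
\begin{aligned}
\|V\|(\bB_s(x))&\le Ks^m&&\text{if }x\in\Gamma,\\
\|V\|(\bB_s(x))&\ge K^{-1}s^m&&\text{if }x\in\spt\|V\|\text{ and }s<\dist(x,\Gamma).
\end{aligned}
\end{equation}

\begin{theorem}[Blowups are open books]\label{thm:books}
Let $\Gamma\subset U$ be as in Theorem \ref{thm:main}. Let $V$ be an $m$-varifold in $U$ that has bounded $F$-mean curvature in $U\setminus\Gamma$ and satisfies \eqref{eq:AR} locally. Then for $\cH^{m-1}$-a.e.\ $p\in\Gamma$, every blowup of $V$ at $p$ is a finite sum of half-hyperplanes bounded by $T_p\Gamma$, each with constant multiplicity.
\end{theorem}

\begin{remark}[On the hypotheses of Theorem \ref{thm:eps}]
No upper or lower mass ratio bound is assumed. Hypothesis (b) is the boundary counterpart of the slab condition in \cite{All86}. When the lower bound in \eqref{eq:AR} holds, it follows from (c) in a smaller ball, with a larger constant that vanishes with $\varepsilon$. If $\Gamma$ is smooth and $V$ is stationary, Schauder theory makes $V$ smooth up to $\Gamma$.
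\end{remark}

\begin{remark}[On the size of the singular set]
The exponent $\sigma$ comes from a compactness argument, and we do not know its optimal value. In particular, we do not decide whether the singular set is empty when $m=2$, as it is for the area. By Theorem \ref{thm:main}(ii), a singular point in $\R^3$ would have to be an accumulation point of infinitely many disjoint M\"obius bands in $T$.
\end{remark}

\subsection{Outline of the proof}
Suppose that $\Gamma=\R^{m-1}\times\{0\}^2$, and let $(r,\theta)$ be polar coordinates in the last two variables. Following \cite{NR}, we control the surface through $\theta$. Since $\theta$ now takes values in a circle, we do so in two stages: first on average, and then pointwise where the average is small.

\subsubsection{A square function bound for the polar angle}
The gradient of $\theta$ is globally defined even though $\theta$ is not. Let $e_\theta=r\nabla\theta$. Because $F$ is even, $\nabla F(e_\theta)$ has mean zero on the circle, so there is a bounded vector field $Z=Z(\theta)$ with $Z'=\nabla F(e_\theta)$. Convexity of $F$ makes the anisotropic divergence of $Z$ nonnegative on every hyperplane, and the first variation formula gives
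\begin{equation}\label{eq:intro}
\int_{\bB_\rho(p)}r\,|\nabla^V\theta|^2\,d\|V\|\le C\rho^{m-1}\qquad\text{for }p\in\Gamma.
\end{equation}
This Carleson measure estimate takes the place of the bound $\theta\in L^\infty$ in \cite{NR}. It says that at most locations and scales, $V$ is nearly tangent to the level sets of $\theta$, and hence close to an open book. A book that minimizes modulo two has a single page.

\subsubsection{Trapping the polar angle}
Once $V$ is close to a half-hyperplane, we use a barrier that touches $\Gamma$ at a given point and opens up away from it. The barrier confines $V$ to a thin wedge along $\Gamma$, so that $\theta$ becomes single-valued and small. This gives flatness at every scale, but no control on the number of sheets. We count sheets by an induction toward $\Gamma$: a linear vector field bounds the mass of a tube by the mass of the surrounding shell, and the interior theorem resets the multiplicity to one at each step.

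\subsection{Further discussion}
Three ideas are taken from \cite{NR}: the polar angle as a substitute for monotonicity, the barrier tangent to $\Gamma$ and widened at its ends, and the resolution of a union of half-hyperplanes by convexity. The main theorem of \cite{NR} is used only for Theorem \ref{thm:main}(ii). For the area, $Z$ is the gradient of the distance to $\Gamma$, which is the field used in \cite{All75}. The inequality in Lemma \ref{lem:Q} underlies \cite{All86}; it is the codimension one case of the scalar atomic condition of \cite{DT}, and related fields appear in \cite{DP}. The passage from a Carleson estimate to a dimension bound is in the style of David and Semmes \cite{DaS}.

\section{Notation and background}\label{sec:notation}

We write $\bB_s(p)$ for open balls in $\R^{m+1}$, $\bB_s=\bB_s(0)$, and $e=e_{m+1}$. Constants depend on $m$, $F$, $\alpha$, and on $K$ when \eqref{eq:AR} is assumed. We refer to \cite{Fed,Sim} for varifolds, currents, and flat chains.

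\subsection{Integrands and varifolds}
The integrand $F$ is positive and smooth on $\R^{m+1}\setminus\{0\}$, satisfies $F(t\nu)=|t|F(\nu)$, and $D^2F(\nu)$ is positive definite on $\nu^\perp$ for $\nu\ne0$. We describe hyperplanes by their unit normals $\pm\nu$. The first variation of an $m$-varifold $V$ is
\[
\delta_FV(X)=\int\dive_\nu X\,dV,\qquad \dive_\nu X:=F(\nu)\dive X-\nu\cdot\big(DX\,\nabla F(\nu)\big).
\]
In particular,
\begin{equation}\label{eq:rankone}
DX=a\otimes b\quad\Longrightarrow\quad\dive_\nu X=F(\nu)\,a\cdot b-(\nu\cdot a)\,(b\cdot\nabla F(\nu)).
\end{equation}
We say that $V$ has \emph{$F$-mean curvature at most $\Lambda$} in an open set $U$ if $|\delta_FV(X)|\le\Lambda\int|X|\,d\|V\|$ for all $X\in C^1_c(U;\R^{m+1})$. It is \emph{stationary} if $\Lambda=0$. We use Allard's interior theorem in its sequential form.

\begin{theorem}[\cite{All86}]\label{thm:allard}
Let $\Pi$ be a hyperplane, and let $V_j$ be integral varifolds in an open set $U$ with $F$-mean curvature at most $\Lambda_j\to0$. Suppose that $\|V_j\|\rightharpoonup\cH^m\res\Pi$ in $U$, and that $\dist(\cdot,\Pi)\to0$ uniformly on $\spt\|V_j\|\cap U'$ for each $U'\Subset U$. Then in each $U'\Subset U$, for large $j$, $V_j$ is the multiplicity one graph over $\Pi$ of a function $u_j$, and $u_j\to0$ in $C^1$.
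\end{theorem}

\subsection{Minimizers modulo two}
A rectifiable $m$-chain $T$ modulo two in $U$ is identified with a rectifiable set of locally finite measure, and also with the associated multiplicity one varifold. Addition of chains is the symmetric difference. We set $\bF(T;B)=\int_BF(\nu)\,d\|T\|$.

\begin{definition}[Minimizers and regular points]
We call $T$ an \emph{$\bF$-minimizer modulo two with boundary $\Gamma$} if $\partial T=\Gamma$ modulo two in $U$, and
\[
\bF(T;B)\le\bF(T+\partial A;B)
\]
for every ball $B\Subset U$ and every set of finite perimeter $A\Subset B$. A point $p\in\Gamma$ is \emph{regular} if near $p$ the support of $T$ is an embedded $C^{1,\beta}$ hypersurface with boundary $\Gamma$, for some $\beta>0$. The set of interior regular points is denoted by ${\rm Reg}_iT$.
\end{definition}

In a ball disjoint from $\Gamma$, such a $T$ is the boundary of a minimizer of the anisotropic perimeter. In particular, $T$ is stationary in $U\setminus\Gamma$.

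\subsection{Polar coordinates around a curved boundary}

\begin{definition}[Charts]
A \emph{$\kappa$-chart} for $\Gamma$ in a ball $B$ centered on $\Gamma$ is a map $y\in C^{1,\alpha}(B;\R^2)$, smooth off $\Gamma$, such that $\Gamma\cap B=\{y=0\}$ and
\begin{equation}\label{eq:chart}
\|Dy-P\|_{C^{0,\alpha}}\le\kappa,\qquad |D^2y|\le\kappa|y|^{\alpha-1}
\end{equation}
for some linear $P:\R^{m+1}\to\R^2$ with $PP^T={\rm Id}$.
\end{definition}

We always take $\kappa$ small. If $z$ is the projection onto $\ker P$, then $(z,y)$ are $C^{1,\alpha}$ coordinates, and $|y|$ is comparable to the distance to $\Gamma$. For $p\in\Gamma$ and $s\le1$, the map $s^{-1}y(p+s\,\cdot)$ is a $\kappa$-chart for $(\Gamma-p)/s$.

If $\Gamma$ is the graph of $g$ with $g(0)=0$ and $\|Dg\|_{C^{0,\alpha}}\le\varepsilon$, then it has a $C\varepsilon$-chart in $\bB_2$ with $Px=(x_m,x_{m+1})$. Indeed, take $y=Px-G$, where $G$ is the Whitney extension of the $1$-jet of $x\mapsto g(z)$ along $\Gamma\cap\overline{\bB}_3$; see \cite[Chapter VI, \S2]{Ste}. So every $C^{1,\alpha}$ boundary has charts with arbitrarily small $\kappa$ after rescaling.

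\begin{definition}[Polar angle and tilt]
Given a chart, set $r=|y|$ and $\theta=\arg y\in\R/2\pi\mathbb Z$. With $n(t)=(-\sin t,\cos t)$, we define, off $\Gamma$,
\[
b=r\nabla\theta=Dy^Tn(\theta),\qquad \tl(x,\nu)=|\nu\wedge b(x)|.
\]
Thus $1/2\le|b|\le2$ and $\tl=r|\nabla^V\theta|$.
\end{definition}

\section{Preliminary results}

\subsection{Convexity and the maximum principle}
Set
\[
Q(\nu,b)=F(\nu)F(b)-(\nu\cdot\nabla F(b))\,(b\cdot\nabla F(\nu)).
\]
By \eqref{eq:rankone}, this is the value of $\dive_\nu X$ when $DX=\nabla F(b)\otimes b$.

\begin{lemma}[Convexity inequality]\label{lem:Q}
If $|\nu|=1$ and $b\neq0$, then $Q(\nu,b)\ge c\,|\nu\wedge b|^2/|b|$.
\end{lemma}

\begin{proof}
By homogeneity we may take $|b|=1$. Uniform ellipticity gives $F(\nu)-\nu\cdot\nabla F(\pm b)\ge c|\nu\mp b|^2$. Since $\nabla F$ is odd, it follows that $F(\nu)-|\nu\cdot\nabla F(b)|\ge c|\nu\wedge b|^2$. In the same way $|b\cdot\nabla F(\nu)|\le F(b)$. Hence $Q\ge F(b)\big(F(\nu)-|\nu\cdot\nabla F(b)|\big)$, which gives the claim.
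\end{proof}

\begin{lemma}[Constancy]\label{lem:const}
Let $W$ be stationary in $U$ and supported in a hyperplane $\Pi$, with $U\cap\Pi$ connected. Then $W$ is a constant multiple of $\Pi$.
\end{lemma}

\begin{proof}
Rotate so that $\Pi=e^\perp$, and let $\zeta\in C^1_c(U)$. Testing with $x_{m+1}\zeta\,\nabla F(e)$ gives $\int\zeta\,Q(\nu,e)\,dW=0$, so $\nu=\pm e$ almost everywhere. Testing with $\zeta e_i$ then gives $\int\partial_i\zeta\,d\|W\|=0$ for $i\le m$.
\end{proof}

The next lemma is well known \cite{SW,DDH}. We include the short argument.

\begin{lemma}[Maximum principle]\label{lem:max}
Let $V$ have $F$-mean curvature at most $\Lambda$ near $x_0\in\spt\|V\|$. Suppose that $\varphi$ is $C^2$ near $x_0$, that $\nabla\varphi(x_0)\ne0$, and that $\varphi|_{\spt\|V\|}$ has a local maximum at $x_0$. Then $\tr\big(D^2F(\nabla\varphi)D^2\varphi\big)\le C\Lambda$ at $x_0$.
\end{lemma}

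\begin{proof}
Subtracting $\varphi(x_0)+|x-x_0|^4$, we may assume that the maximum is strict and equal to zero. For small $t>0$ let $w=(\varphi+t)_+$ and $A=D^2F(\nabla\varphi)$. On $\spt\|V\|$ near $x_0$ we have $w\le t$, and the support of $w$ there shrinks to $x_0$ as $t\to0$. So we may test with $X=w^2\nabla F(\nabla\varphi)$, for which
\[
\dive_\nu X=2w\,Q(\nu,\nabla\varphi)+w^2F(\nu)\tr(AD^2\varphi)-w^2(A\nu)\cdot\big(D^2\varphi\,\nabla F(\nu)\big).
\]
As $A\nabla\varphi=0$, we have $|A\nu|\le C_\varphi|\nu\wedge\nabla\varphi|$. By Lemma \ref{lem:Q} and Young's inequality, the first and third terms add up to at least $-C_\varphi w^3$. Therefore
\[
\int w^2\big(F(\nu)\tr(AD^2\varphi)-C_\varphi t\big)\,dV\le\Lambda\sup|\nabla F|\int w^2\,dV.
\]
Divide by $\int w^2\,dV>0$ and let $t\to0$.
\end{proof}

\subsection{Mass ratio bounds and compactness modulo two}

\begin{lemma}\label{lem:compact}
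Let $T$ be an $\bF$-minimizer modulo two in $\bB_2$ whose boundary has a chart in $\bB_2$. Then $T$ satisfies \eqref{eq:AR} with $K=K(m,F)$.

Moreover, let $T_j$ be such minimizers with $\kappa_j$-charts, where $\kappa_j\to0$. Then a subsequence converges locally in the flat norm to a minimizer $T_\infty$ whose boundary is a linear subspace $L$, and $\bF(T_j;\cdot)\rightharpoonup\bF(T_\infty;\cdot)$ as measures in $\bB_2$.
\end{lemma}

\begin{proof}
The lower bound is the usual one for anisotropic perimeter minimizers. Let $S=\{y_2=0<y_1\}$. Since $T+S$ is a cycle, $T=S+\partial E$ for a set $E$ of locally finite perimeter. For $x\in\Gamma$, comparison with $T+\partial(E\cap\bB_s(x))$ gives
\[
\bF(T;\bB_s(x))\le\bF(S;\bB_s(x))+Cs^m\le Cs^m.
\]

For the second statement, pass to a subsequence with $P_j\to P$, and let $L=\ker P$. The coordinates $(z,y_j)$ converge in $C^1$ to an isometry. After changing variables, we may therefore assume that $T_j=S+\partial E_j$ with $S$ a fixed half-hyperplane, and that $T_j$ minimizes up to a factor $1+o(1)$. The comparison above, which applies in any ball, bounds the perimeters locally. So along a subsequence $E_j\to E$ in $L^1_{\rm loc}$, and we set $T_\infty=S+\partial E$.

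Away from $L$ all these chains are locally boundaries of sets, and $\cH^m(L)=0$. Hence $\bF$ is lower semicontinuous along the sequence on open sets. Now fix a center. For almost every radius, the ball $B\Subset\bB_2$ has the property that, along a subsequence, the traces of $E_j$ on $\partial B$ converge in $L^1$. If $E'\Delta E\Subset B$, then replacing $E_j$ by $E'$ in $B$ gives
\[
\limsup_j\bF(T_j;B)\le\bF(S+\partial E';B).
\]
The choice $E'=E$ yields the convergence of the measures, and a general $E'$ yields minimality.
\end{proof}

\subsection{Minimizing books}

\begin{lemma}\label{lem:onepage}
Let $T$ be an $\bF$-minimizer modulo two in $\bB_1$ whose boundary is a linear subspace $L$. If $T=H_1+\dots+H_k$ for distinct half-hyperplanes bounded by $L$, then $k=1$.
\end{lemma}

\begin{proof}
Since $\partial T=L$, the number $k$ is odd. If $k\ge3$, then two of the pages, say $H_1$ and $H_2$, are not opposite. Let $\Delta\subset L^\perp$ be the triangle with a vertex at $0$ and unit sides along $H_1$ and $H_2$, and let $n_1,n_2$ be the outer normals of these sides. The outer normal of the third side, multiplied by its length, is $-(n_1+n_2)$. For $A=(L\cap\bB_{1/2})\times t\Delta$ and small $t>0$,
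\[
\bF(T+\partial A;\bB_1)-\bF(T;\bB_1)\le c\,t\big(F(n_1+n_2)-F(n_1)-F(n_2)\big)+Ct^2.
\]
As $n_1$ and $n_2$ are linearly independent, the bracket is negative. This contradicts minimality.
\end{proof}

\section{A barrier and the boundary $\varepsilon$-regularity theorem}

In this section we prove Theorem \ref{thm:eps}.

\begin{assumption}\label{ass:flat}
The pair $V,\Gamma$ satisfies the hypotheses of Theorem \ref{thm:eps} for a small $\varepsilon$, and $y$ is a $C\varepsilon$-chart with $Px=(x_m,x_{m+1})$.
\end{assumption}

By (b) and (c), we then have
\begin{equation}\label{eq:slab}
|y_2|\le C\varepsilon\ \text{ and }\ |y|\le y_1+C\varepsilon\ \text{ on }\spt\|V\|,\qquad\|V\|(\bB_{9/10})\le C.
\end{equation}

\subsection{Barrier construction}

\begin{proposition}[Trapping of the polar angle]\label{prop:trap}
For every small $\delta>0$ there is $\varepsilon(\delta)>0$ such that, under Assumption \ref{ass:flat} with $\varepsilon\le\varepsilon(\delta)$,
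\[
\spt\|V\|\cap\{|z|\le1/2,\ |y|\le1/4\}\subset\{|y_2|\le\delta y_1\}.
\]
\end{proposition}

\begin{proof}
Fix $|z_0|\le1/2$ and a sign. On the set $R=\{|z-z_0|\le1/4,\ |y|\le1/4\}\Subset\bB_1$, consider
\[
\varphi=\pm y_2-\delta y_1+\frac\delta4|y|^{1+\alpha}-\gamma\delta|z-z_0|^2,
\]
where $\gamma>0$ is a small constant depending on $m$, $F$, and $\alpha$. We claim that $\varphi\le0$ on $\spt\|V\|\cap R$. Evaluating at $z=z_0$ then gives the proposition.

Clearly $\varphi\le0$ on $\Gamma$. By \eqref{eq:slab},
\[
\varphi\le C\varepsilon-\tfrac34\delta|y|-\gamma\delta|z-z_0|^2\qquad\text{on }\spt\|V\|\cap R.
\]
So $\varphi<0$ on $\spt\|V\|\cap\partial R$ if $\varepsilon\ll\gamma\delta$. A positive maximum would thus be attained at an interior point of $R$ off $\Gamma$.

At such a point $|\nabla\varphi\mp e|\le C\delta$. The matrix $A=D^2F(\nabla\varphi)$ is bounded, nonnegative, and uniformly positive on $\nabla\varphi^\perp$. Since $\nabla y_1$ is almost orthogonal to $\nabla\varphi$, we get $A[\nabla y_1,\nabla y_1]\ge c$. The Hessian of $|y|^{1+\alpha}$ as a function on $\R^2$ is at least $\alpha|y|^{\alpha-1}{\rm Id}$. The chain rule and \eqref{eq:chart} therefore give
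\[
\tr(AD^2\varphi)\ge c\,\delta|y|^{\alpha-1}-C\gamma\delta-C\varepsilon|y|^{\alpha-1}\ge c\,\delta/2,
\]
provided we choose first $\gamma$ and then $\varepsilon/\delta$ small. This contradicts Lemma \ref{lem:max} when $\varepsilon\ll\delta$.
\end{proof}

\subsection{Mass near the boundary}
Let $\rho_k=2^{-k}$ and $s_k=\frac14+\sum_{i\ge k}\sqrt{\rho_i}$. We say that $V$ \emph{satisfies $(G_k)$} if, over the region
\[
\Omega_k=\{(z,y_1):|z|<s_k,\ \rho_k<y_1<1/8\},
\]
it is the multiplicity one graph $y_2=u(z,y_1)$ of a $C^1$ function with $|\nabla u|\le1/100$.

\begin{lemma}[Mass bound]\label{lem:mass}
There are $k_0$ and $C$ such that the following holds under Assumption \ref{ass:flat}, for $\varepsilon$ small. If $k\ge k_0$, $V$ satisfies $(G_k)$, and $p=(z_0,g(z_0))$ with $|z_0|<s_{k+1}$, then $\|V\|(\bB_{8\rho_k}(p))\le C\rho_k^m$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_k$. Consider the field $Y=y_1e_m+M\,y_2\nabla F(e)$. By \eqref{eq:rankone} and \eqref{eq:chart},
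\[
\dive_\nu Y=\big[F(\nu)-\nu_m\partial_mF(\nu)\big]+M\,Q(\nu,e)+O(M\varepsilon).
\]
The bracket equals $F(e)$ at $\nu=\pm e$. By Lemma \ref{lem:Q}, we can thus fix $M$ so that, for small $\varepsilon$,
\begin{equation}\label{eq:Y}
\dive_\nu Y\ge c>0\quad\text{for all }\nu,\qquad|Y|\le C|y|.
\end{equation}

For a constant $A\ge20$ to be chosen, set
\[
E(z)=\exp\Big(-\frac{\sqrt{\rho^2+|z-z_0|^2}}{A\rho}\Big),\qquad E_0=\exp\Big(-\frac1{A\sqrt\rho}\Big),\qquad\zeta=(E-E_0)_+^2.
\]
Then $\zeta$ is $C^1$, it vanishes for $|z-z_0|\ge\sqrt\rho$, and $|\nabla\zeta|\le2(\zeta+E_0)/(A\rho)$. Once $A$ is fixed, we take $k_0$ so large that $s_{k_0}<1/2$, $9\rho_{k_0}<1/8$, and $E_0\le1/4$. Then $\zeta\ge1/10$ for $|z-z_0|\le8\rho$.

Let $\eta=\eta(|y|)\in[0,1]$ equal $1$ for $|y|\le2\rho$ and $0$ for $|y|\ge4\rho$, with $|\nabla\eta|\le C/\rho$. The field $\zeta\eta Y$ is admissible in the first variation. Indeed, by \eqref{eq:Y}, cutting it off at distance $t$ from $\Gamma$ produces an error of at most a constant times $\|V\|(\bB_{9/10}\cap\{0<|y|<2t\})$, which tends to zero with $t$. Using also $\|V\|(\Gamma)=0$, we obtain
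\[
c\int\zeta\eta\,d\|V\|\le\Big(\frac CA+C\varepsilon\Big)\int\zeta\eta\,d\|V\|+CE_0\|V\|(\bB_{9/10})+C\int_{\{2\rho\le|y|\le4\rho\}}\zeta\,d\|V\|.
\]
Fix $A$ so that the first term on the right can be absorbed. The second term is at most $C\rho^m$, since $E_0$ decays faster than any power of $\rho$. By Proposition \ref{prop:trap} and $s_{k+1}+\sqrt\rho=s_k$, the last integral involves only the graph over $\Omega_k$. It is therefore at most $C\rho\int E^2\,dz\le C\rho^m$.

This bounds the mass of $\bB_{8\rho}(p)\cap\{|y|\le2\rho\}$. In the rest of $\bB_{8\rho}(p)$, $V$ is part of the graph over $\Omega_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eps}}
We proceed in three steps.

\smallskip
\noindent\emph{Step 1: $(G_{k_0})$ holds for small $\varepsilon$.} The closure of $\Omega_{k_0}$ is at a fixed positive distance from $\partial H$ and from $\partial\bB_1$. So this follows from Theorem \ref{thm:allard}, applied in $\bB_1\cap\{x_m>\rho_{k_0}/2\}$ along any sequence with $\varepsilon\to0$.

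\smallskip
\noindent\emph{Step 2: for small $\varepsilon$, $(G_k)$ implies $(G_{k+1})$ for all $k\ge k_0$.} Otherwise there are $\varepsilon_j\to0$, $k_j\ge k_0$, and varifolds $V_j$ that satisfy $(G_{k_j})$ but not $(G_{k_j+1})$. The graph property is local in the base. Hence there are $z_j$ and $t_j$, with $|z_j|<s_{k_j+1}$ and $t_j\in[1/2,1]$, such that it fails over every neighborhood of $(z_j,t_j\rho_{k_j})$.

Let $\tilde V_j$ be the rescaling of $V_j$ by the factor $\rho_{k_j}^{-1}$ about $(z_j,g_j(z_j))$. The rescaled charts converge to $P$ in $C^1(\bB_8)$, and the bounds on the mean curvature tend to zero. By Proposition \ref{prop:trap}, applied with $\delta_j\to0$, the distance to $H$ tends to zero uniformly on $\spt\|\tilde V_j\|\cap\bB_8$. By Lemma \ref{lem:mass}, a subsequence converges in $\bB_8$ to a varifold $W$. By Lemma \ref{lem:const}, $W$ is a constant multiple $c_0$ of $H$ in $\bB_8\cap\{x_m>0\}$.

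In $\bB_8\cap\{x_m>2\}$ each $\tilde V_j$ is a multiplicity one graph. There the projection of the measure $|\nu\cdot e|\,\|\tilde V_j\|$ onto $e^\perp$ is Lebesgue measure, so $c_0=1$. Theorem \ref{thm:allard} now shows that the $\tilde V_j$ are multiplicity one graphs that converge to $H$ in $C^1$, locally in $\bB_8\cap\{x_m>0\}$. This contradicts the choice of $(z_j,t_j)$.

\smallskip
\noindent\emph{Step 3: conclusion.} By Steps 1 and 2 and Proposition \ref{prop:trap}, in $\{|z|<1/4,\ y_1<1/8\}$ the varifold $V$ is the multiplicity one graph of a function $u$ on $\{y_1>0\}$. This function satisfies $|\nabla u|\le1/100$ and vanishes on $\{y_1=0\}$.

In the original coordinates, $V$ is therefore given in $\bB_{1/10}$ by the graph of a Lipschitz function $v$ on the $C^{1,\alpha}$ domain $\{x_m>g_1(z)\}$, with boundary values $g_2$. Vertical variations give
\[
\dive\big[\nabla f(\nabla v)\big]\in L^\infty,\qquad f(q):=F(-q,1).
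\]
Since $\nabla v$ is bounded, this equation is uniformly elliptic. Bounded weak solutions of such equations, with $C^{1,\alpha}$ domain and boundary data, are $C^{1,\beta}$ up to the boundary \cite[Theorem 1]{Lie}. \qed

\section{A square function bound for the polar angle}

In this section we prove \eqref{eq:intro} for curved boundaries and deduce Theorem \ref{thm:books}.

\begin{assumption}\label{ass:AR}
The boundary $\Gamma$ has a chart $y$ in $\bB_2$. The varifold $V$ has $F$-mean curvature at most $1$ in $\bB_2\setminus\Gamma$ and satisfies \eqref{eq:AR}.
\end{assumption}

Covering $\Gamma$ by balls of radius comparable to $t$, we find that
\begin{equation}\label{eq:tube}
\|V\|\big(\bB_\rho(p)\cap\{r\le t\}\big)\le C\,t\rho^{m-1}\qquad\text{for }p\in\Gamma\cap\overline{\bB}_{1/2},\ \rho\le1,\ t>0.
\end{equation}
In particular $\|V\|(\Gamma\cap\bB_1)=0$.

\subsection{The angular vector field}

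\begin{theorem}[Carleson estimate]\label{thm:carleson}
Under Assumption \ref{ass:AR}, the measure $\mu(B):=\int_{B\setminus\Gamma}r^{-1}\tl^2\,dV$ satisfies
\[
\mu(\bB_\rho(p))\le C\rho^{m-1}\qquad\text{for }p\in\Gamma\cap\overline{\bB}_{1/2},\ \rho\le1/2.
\]
\end{theorem}

\begin{proof}
For $x\notin\Gamma$, define
\[
Z(x)=-\frac12\int_{\theta(x)}^{\theta(x)+\pi}\nabla F\big(Dy(x)^Tn(t)\big)\,dt.
\]
The integrand is $2\pi$-periodic, so $Z$ is well defined, smooth, and bounded. Recall that $n(\theta+\pi)=-n(\theta)$ and that $\nabla F$ is odd. Differentiating the endpoints therefore contributes $\nabla F(b)\otimes\nabla\theta$. Differentiating under the integral contributes $O(|D^2y|)$. Hence
\[
DZ=r^{-1}\nabla F(b)\otimes b+O(r^{\alpha-1}),
\]
and Lemma \ref{lem:Q} gives
\begin{equation}\label{eq:divZ}
\dive_\nu Z=r^{-1}Q(\nu,b)+O(r^{\alpha-1})\ge c\,r^{-1}\tl^2-Cr^{\alpha-1}.
\end{equation}

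Let $\chi\in C^1_c(\bB_{2\rho}(p);[0,1])$ equal $1$ on $\bB_\rho(p)$, with $|\nabla\chi|\le2/\rho$. Let $\xi=\xi(r)\in[0,1]$ vanish for $r\le t$ and equal $1$ for $r\ge2t$, with $|\nabla\xi|\le C/t$. Testing with $\chi\xi Z$ and using \eqref{eq:divZ}, we get
\[
c\int\chi\xi\,\frac{\tl^2}r\,dV\le C\int_{\bB_{2\rho}(p)}\Big(\frac1\rho+r^{\alpha-1}+\frac1t\mathbf 1_{\{r\le2t\}}\Big)\,d\|V\|.
\]
By \eqref{eq:tube}, each of the three terms is at most $C\rho^{m-1}$; for the second one, sum over dyadic ranges of $r$. Now let $t\to0$.
\end{proof}

\subsection{Limits with vanishing tilt}

\begin{lemma}\label{lem:books}
Let $V_j,\Gamma_j,y_j$ satisfy Assumption \ref{ass:AR} with the same $K$, and with mean curvature bounds tending to zero. Suppose that $y_j$ converges in $C^1(\bB_1)$ to a linear map with kernel $L$, and that $\int_{\bB_1}\tl_j^2\,dV_j\to0$. Then any subsequential limit $W$ of $V_j$ is, in $\bB_1$, a finite sum of half-hyperplanes bounded by $L$ with constant multiplicities.
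\end{lemma}

\begin{proof}
By \eqref{eq:tube}, $\|W\|(L\cap\bB_1)=0$, and $W$ is stationary in $\bB_1\setminus L$. Let $(z,r,\theta)$ now denote the usual cylindrical coordinates around $L$, with frame $e_i,e_r,e_\theta$. The level sets of the limiting polar angle are the half-hyperplanes bounded by $L$. So $b_j/|b_j|\to\pm e_\theta$ locally uniformly off $L$, and $\nu=\pm e_\theta$ holds $W$-almost everywhere in $\bB_1$.

Let $\zeta\in C^1_c(\bB_1\setminus L)$. For $\nu=\pm e_\theta$, \eqref{eq:rankone} gives
\[
\dive_\nu(\zeta e_i)=F(e_\theta)\,\partial_{z_i}\zeta,\qquad\dive_\nu(\zeta e_r)=F(e_\theta)\,\partial_r\zeta.
\]
For the second identity we used $De_r=r^{-1}e_\theta\otimes e_\theta$ and $e_\theta\cdot\nabla F(e_\theta)=F(e_\theta)$. Thus the measure $F(e_\theta)\|W\|$ has vanishing derivatives in $z$ and $r$. It is therefore equal to $dz\,dr\,d\lambda(\theta)$ for a finite measure $\lambda$ on the circle.

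The lower bound in \eqref{eq:AR} passes to the limit. Applied on arbitrarily small balls, it shows that every point of $\spt\lambda$ is an atom of mass at least $c$. Hence $\spt\lambda$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:books}]
The statement is local, so we may work under Assumption \ref{ass:AR}. By Theorem \ref{thm:carleson}, $\mu$ is finite in $\bB_{1/2}$, and it is concentrated off $\Gamma$. The density theorem \cite[\S3]{Sim} gives $s^{1-m}\mu(\bB_s(p))\to0$ for $\cH^{m-1}$-a.e.\ $p\in\Gamma\cap\bB_{1/2}$. At such a point,
\[
s^{-m}\int_{\bB_s(p)}\tl^2\,dV\le2s^{1-m}\mu(\bB_s(p))\longrightarrow0.
\]
The rescaled charts converge to $Dy(p)$, whose kernel is $T_p\Gamma$. So Lemma \ref{lem:books} applies to any blowup sequence, in a ball of any fixed radius.
\end{proof}

\section{Partial regularity modulo two}

It remains to prove Theorem \ref{thm:main}.

\subsection{Regularity from small tilt}

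\begin{lemma}\label{lem:half}
In the setting of Lemma \ref{lem:compact}, suppose that $T_\infty$ is a half-hyperplane in $\bB_1$. Then $0$ is a regular point of $T_j$ for infinitely many $j$.
\end{lemma}

\begin{proof}
Rotate so that the half-hyperplane is $H$, and let $W$ be a subsequential varifold limit of $T_j$. Then $F(\nu)W$ has weight $F(e)\cH^m\res H$ in $\bB_1$. By Lemma \ref{lem:const}, $\|W\|=\cH^m\res H$ there. The lower bound in \eqref{eq:AR} then forces the distance to $H$ to tend to zero uniformly on $\spt T_j\cap\bB_{3/4}$. The boundaries are graphs over $L$ whose $C^{1,\alpha}$ norms tend to zero. For large $j$ along the subsequence, Theorem \ref{thm:eps} thus applies in $\bB_{1/2}$.
\end{proof}

\begin{proposition}[Small tilt implies regularity]\label{prop:tilt}
There is $\eta=\eta(m,F,\alpha)>0$ with the following property. If $T$ is an $\bF$-minimizer modulo two in $\bB_2$, its boundary has an $\eta$-chart in $\bB_2$, and $\int_{\bB_1}\tl^2\,d\|T\|\le\eta$, then $0$ is a regular point.
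\end{proposition}

\begin{proof}
Otherwise there are counterexamples $T_j$ with $\eta_j\to0$. By Lemmas \ref{lem:compact} and \ref{lem:books}, a subsequence converges as chains to a minimizer $T_\infty$, and as varifolds in $\bB_1$ to a book $\sum_ic_iH_i$ with $c_i>0$. The energy measures of the two limits agree. Since $T_\infty$ has multiplicity one, it follows that $c_i=1$ and $T_\infty=\sum_iH_i$ in $\bB_1$. By Lemma \ref{lem:onepage} there is only one page, and Lemma \ref{lem:half} gives a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
The regular set is relatively open by definition. After rescaling about a point of $\Gamma$, we may assume that $\Gamma$ has an $\eta$-chart in $\bB_2$. It suffices to estimate the set $S$ of singular boundary points in $\overline{\bB}_{1/2}$.

\smallskip
\noindent\emph{Step 1: a singular point costs a fixed amount at each scale.} Let $p\in S$ and $s\le1/4$. By Proposition \ref{prop:tilt} and rescaling, $\int_{\bB_s(p)}\tl^2\,d\|T\|>\eta s^m$. Since $\tl\le2$, \eqref{eq:tube} provides $\lambda=\lambda(m,F,\alpha)>0$ such that at least half of this amount comes from
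\[
A(p,s):=\bB_s(p)\cap\{r\ge\lambda s\}.
\]
On this set $r\le2s$, and so
\begin{equation}\label{eq:cost}
\mu(A(p,s))\ge\eta s^{m-1}/4.
\end{equation}

\smallskip
\noindent\emph{Step 2: packing.} Fix $p_0\in S$ and $\rho\le1/4$. For $k\ge0$, let $\mathcal N_k$ be a maximal $2^{-k}\rho$-separated subset of $S\cap\overline{\bB}_\rho(p_0)$. The sets $A(p,2^{-k}\rho)$, with $k\ge0$ and $p\in\mathcal N_k$, lie in $\bB_{2\rho}(p_0)$. They have bounded overlap: the value of $r$ at a point determines $k$ up to a bounded number of choices, and for each $k$ the centers are separated. By \eqref{eq:cost} and Theorem \ref{thm:carleson},
\[
\sum_{k\ge0}2^{-k(m-1)}\,\#\mathcal N_k\le C.
\]
For $k\le J$, the closed balls of radius $2^{-k}\rho$ centered on $\mathcal N_k$ cover $\mathcal N_J$. Since $\mathcal N_J\subset\Gamma$, each of them contains at most $C2^{(J-k)(m-1)}$ points of $\mathcal N_J$. Summing over $k=1,\dots,J$, we get
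\[
J\,2^{-J(m-1)}\,\#\mathcal N_J\le C_*,\qquad C_*=C_*(m,F,\alpha).
\]

\smallskip
\noindent\emph{Step 3: iteration.} Fix an integer $J\ge2C_*$. By Step 2, $S\cap\overline{\bB}_\rho(p_0)$ is covered by at most $2^{J(m-1)-1}$ closed balls of radius $2^{-J}\rho$ centered on $S$. Repeating this $\ell$ times, we cover it by $2^{\ell J(m-1-1/J)}$ balls of radius $2^{-\ell J}\rho$. This proves (i) with $\sigma=1/J$. \qed

\subsection{Proof of Theorem \ref{thm:main}(ii)}
Near a regular point, ${\rm Reg}_iT$ is clearly orientable. For the converse we use \cite[Theorem 1.1]{NR}. It states that an $\bF$-minimizing integral $m$-current with multiplicity one differentiable boundary has, at each boundary point, a blowup of the form $q\cur{\Pi^+}-(q-1)\cur{-\Pi^+}$, where $q\in\mathbb N$ and $\Pi^+$ is a half-hyperplane.

Let $B$ be a small ball about $p$ in which ${\rm Reg}_iT$ is orientable, and orient its components $C_i$ arbitrarily. The current $R=\sum_i\cur{C_i}$ reduces to $T$ modulo two and has the same energy. Reduction modulo two does not increase the energy of a competitor. Hence $R$, and with it each $\cur{C_i}$, is $\bF$-minimizing among integral currents.

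The interior singular set is $\cH^{m-2}$-null \cite{SSA}, so $\cur{C_i}$ has no boundary in $B\setminus\Gamma$. By the constancy theorem, $\partial\cur{C_i}=k_i\cur\Gamma$ in $B$ for some $k_i\in\mathbb Z$. White's decomposition \cite{Whi} splits $\cur{C_i}$, when $k_i\ne0$, into $|k_i|$ currents with boundary $\pm\cur\Gamma$ whose mass measures add up. Since $C_i$ is connected and has multiplicity one, $|k_i|\le1$. A current with boundary $\pm\cur\Gamma$ has a definite amount of mass in $B$, so only finitely many $k_i$ are nonzero. Their number is odd because $\partial T=\Gamma$ modulo two. We may therefore choose the orientations so that $\partial R=\cur\Gamma$.

By \cite{NR}, some sequence of rescalings of $R$ about $p$ converges to $q\cur{\Pi^+}-(q-1)\cur{-\Pi^+}$. Exactly one of $q$ and $q-1$ is odd. The corresponding rescalings of $T$ thus converge modulo two to a single half-hyperplane. By Lemmas \ref{lem:compact} and \ref{lem:half}, $p$ is regular. \qed

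\end{document}
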